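# The Rayleigh–Jeans Singularity and the Growth Law of the Condensate in the bosonic Boltzmann–Nordheim Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatially homogeneous Boltzmann–Nordheim equation for hard-sphere bosons with an isotropic momentum distribution. It has long been expected that, once a condensate has formed, the normal fluid acquires a Rayleigh–Jeans singularity $a(t)/x$ at zero energy, and that $a(t)$ governs the growth of the condensate. We prove this for every conservative measure solution of positive energy, without assumptions on the size or regularity of the data. The asymptotics holds in a scale invariant $L^1$ sense at almost every time after condensation. The condensate mass is absolutely continuous from the condensation time on, and it solves the equation derived by Spohn. The main difficulty is to exclude irregular bursts which would carry mass into the condensate during a null set of times. To do so, we extend to the nonlinear equation the method of positivity-preserving equations for differences, which Bandyopadhyay and Lukkarinen introduced for the linearized three-wave operator.

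## 1. Introduction

In a cold Bose gas a macroscopic fraction of the particles can collect in the state of zero momentum. The standard kinetic model of this process is the Boltzmann–Nordheim equation. For hard spheres in a homogeneous and isotropic state, the occupation number $f_t(x)$ of the energy $x>0$ satisfies

$$
\partial_tf(x)=\frac1{\sqrt x}\iint_{x_1\ge0}dx_2\,dx_3\,\sqrt{\min\{x,x_1,x_2,x_3\}}\,\big[f_2f_3(1+f+f_1)-ff_1(1+f_2+f_3)\big],\tag{1.1}
$$

where $x_1=x_2+x_3-x$ and $f_i=f_t(x_i)$. Bounded solutions can blow up in finite time [8]. Lu [13] constructed global solutions for the mass distribution as a measure,

$$
G_t(dx)=n(t)\,\delta_0(dx)+\sqrt x\,f_t(dx),
$$

where $n(t)$ is the mass of the condensate. We write $t_c=\inf\{t:n(t)>0\}$.

The physical description of the condensed phase [17, 12, 18] is more specific. It asserts that for $t>t_c$

$$
f_t(x)\simeq\frac{a(t)}x\quad(x\to0),\qquad \frac{dn}{dt}=n(t)\Big(\frac{\pi^2}6a(t)^2-\int_0^\infty x f_t(x)\,dx\Big).\tag{1.2}
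$$

Spohn [18] derived the second relation, up to the choice of time unit, by assuming the first. In this paper we prove that both hold for every one of Lu's solutions with positive energy. The precise statement is Theorem 3.1.

Our method comes from the work of Bandyopadhyay and Lukkarinen [1] on the three-wave operator linearized at equilibrium. That operator has a positive kernel, which favours jumps to higher energies and has a singularity $1/|x-y|$. They showed that the differences of a solution obey an equation with a positivity-preserving main part. By comparison with suitable weights, they deduced a marginal smoothing effect. We show that these structures persist for arbitrary solutions of the nonlinear equation. Positivity gives a comparison principle with convex lower barriers, and the upward bias gives barriers of the form $1/x$. The line singularity then removes the singular part of $f_t$. Finally, an equation for differences carries this regularity down to arbitrarily small energies.

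To see why the last step is needed, imagine that $f$ has size $\lambda/R$ at energies of order $R$, with $\lambda$ very large. Such a burst lasts for a time of order $\sqrt R/\lambda$. A background $a/x$ produces only $O(a/\lambda)$ derivatives in that time. Hence smoothing alone cannot rule out a hierarchy of rough bursts, which would give $dn$ a singular part. We show instead that the particles in a burst retain most of the regularity they acquired at higher energies. A regular burst then forces $a\gtrsim\lambda$ on a time interval of comparable length.

It is known that $t_c<\infty$ in many situations; see [8, 14, 2] and, most recently, [15]. These works do not determine the form of $f_t$ near zero. The results closest to ours concern models without the four-wave collisions. Cortés and Escobedo [4] obtained an equation for $n$ in which the flux is a non-negative measure in time, not identified for general solutions. Escobedo [7] constructed local classical solutions of a three-wave system for a special class of data. The linearized problem is treated in [1, 6]. We know of no earlier proof of either relation in (1.2) for general solutions, even in these reduced models.

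The paper is organized as follows. Section 2 contains the estimates that follow from convex test functions. Section 3 contains the main theorem, the barrier arguments and the estimate for differences. A Kato inequality and the computations for the barriers are placed in Appendices A and B. We first recall the weak form of the equation.

### 1.1. The weak formulation and the interaction with the condensate

For $0\le z\le y$ with $y>0$, put

$$
d=y-z,\qquad b(x)=\min\{1,\sqrt{x_+/z}\},\qquad b_*(x)=\min\{b(x),b(y+z-x)\},
$$

with $b(x)=\mathbf 1(x>0)$ if $z=0$. The cubic part of (1.1), tested against $\varphi$ and symmetrized, has a symmetric kernel $K_\varphi(x,y,z)$. It vanishes when two of its arguments vanish, and for $x>0$

$$
\begin{aligned}
3\sqrt{xy}\,K_\varphi={}&b(x)\,[\varphi(x+d)+\varphi(z)-\varphi(x)-\varphi(y)]\\
&+b(x-d)\,[\varphi(x-d)+\varphi(y)-\varphi(x)-\varphi(z)]\\
&+b_*(x)\,[\varphi(y+z-x)+\varphi(x)-\varphi(y)-\varphi(z)].
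\end{aligned}\tag{1.3}
$$

Write $\Delta_d\varphi(x)=\varphi(x+d)+\varphi(x-d)-2\varphi(x)$. For $x\ge y$, (1.3) becomes

$$
3\sqrt{xy}\,K_\varphi=\Delta_d\varphi(x)+b_*(x)\,[\varphi(y+z-x)+\varphi(x)-\varphi(y)-\varphi(z)].\tag{1.4}
$$

Both terms are non-negative for convex $\varphi$, a fact used in [8, 9, 14]. Moreover $|K_\varphi|\le2\operatorname{Lip}\varphi$.

Let $\nu[G](dy,dz)$ be $y^{-1/2}\mathbf 1(y>0)$ times the image of $G\otimes G$ under the map $(\max,\min)$, and let $\nu_t=\nu[G_t]$. The quadratic part of (1.1) is the signed measure

$$
B_t=\Big(\int b_*(x)\,d\nu_t\Big)dx-\Gamma_t(x)\,G_t,\qquad \Gamma_t(x)=\int\frac{x\vee y+\frac13(x\wedge y)}{\sqrt{x\vee y}}\,G_t(dy).
$$

By a *solution* we mean a family of positive measures $G_t$ on $[0,\infty)$, with constant finite mass $M$ and energy $E=\int x\,dG_t$, such that

$$
\frac d{dt}\int\varphi\,dG_t=\iiint K_\varphi\,dG_t^{\otimes3}+\int\varphi\,dB_t,\qquad\varphi\in C^2_b([0,\infty)).\tag{1.5}
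$$

This is Definition 1.2 of [2] for hard spheres. Solutions exist for all data of finite mass and energy [13]. By mollification, the time-integrated form of (1.5) holds for all bounded Lipschitz $\varphi$.

We denote by $g_t$ the restriction of $G_t$ to $(0,\infty)$, so that $f_t=x^{-1/2}g_t$. The density of the absolutely continuous part of $f$ is $f^{\rm ac}$. Functions are identified with the measures they define.

The cubic terms with exactly one particle in the condensate give $nQ(f,f)$, where $Q$ is the symmetric bilinear operator

$$
Q(F_1,F_2)(x)=\int_0^\infty F_2(y)\big[F_1(|x-y|)+F_1(x+y)-2F_1(x)\mathbf 1(y<x)\big]dy-2F_2(x)\int_0^xF_1 .\tag{1.6}
$$

This is the three-wave operator studied in [11]. The kernel in brackets is non-negative whenever $F_1\ge0$ is convex, which extends the positivity used in [1].

## 2. Averaged Estimates for Measure Solutions

From now on $G$ is a solution with $E>0$ and $t_c<\infty$, and $I$ is an arbitrary compact interval in $(t_c,\infty)$. The constants $c,C>0$ may depend on $G$ and $I$. We use each result on a slightly larger interval when necessary.

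### 2.1. The Flux of Particles

Let $\varphi_R(x)=(1-x/R)_+$, and let $C_0$ bound the total variation of $B_t$. Define

$$
J_R(t)=\iiint K_{\varphi_R}\,dG_t^{\otimes3}\ge0,\qquad P(R,t)=\int\varphi_R\,dG_t+C_0t,\qquad P(0,t)=n(t)+C_0t.
$$

Then $J_R\le\partial_tP(R,\cdot)\le J_R+2C_0$, so $P$ is non-decreasing in both variables. For $R\le1$ we also have $\frac d{dt}\int\varphi_R\,dG\ge-C\int\varphi_R\,dG$. Hence $\exp(Ct)n(t)$ is non-decreasing, and $n\ge n_0>0$ on $I$.

For a positive measure $D$, set

$$
Z_k(R)=[kR,(k+1)R),\qquad \mathcal N_R[D]=\sum_{k\ge1}D(Z_k(R))^2,\qquad \mathcal N_R=\mathcal N_R[f_t].
$$

Since $\Delta_y\varphi_R(x)=(y-|x-R|)_+/R$ for $y\le x$, we have

$$
\iint\Delta_{x\wedge y}\varphi_R(x\vee y)\,D(dx)D(dy)\ge\frac12\sum_{k\ge3}D(Z_k(R/4))^2\ge\frac18\mathcal N_R[D].\tag{2.1}
$$

**Lemma 2.1.** *For $R>0$ and $[s,t]\subset I$,*

$$
\int_s^t\Big(\mathcal N_R+\frac{g((0,R])^2}R\Big)dt'\le C\,[P(R,t)-P(0,s)]\le C,\tag{2.2}
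$$

$$
J_R\le C\,f([R/2,\infty))\int\min\{y/R,1\}\,f(dy).\tag{2.3}
$$

*Proof.* Keeping only the triples with $z=0$, we get $J_r\ge n_0\mathcal N_r/8$ from (2.1). Thus $\int_s^t\mathcal N_r\le C[P(R,t)-P(0,s)]$ for all $r\le R$. Also $g((0,R])\le\sum_{j\ge0}(2^{1-j}R\,\mathcal N_{2^{-j}R})^{1/2}$, and Minkowski's inequality gives (2.2). For (2.3), note that both terms on the right of (1.4) are at most $\min\{y/R,1\}\mathbf 1(x\ge R/2)$ when $\varphi=\varphi_R$. ∎

**Lemma 2.2.** *Suppose that $n$ is differentiable at $t_*>t_c$. Then there is $C_*$ such that $g_t((0,R])\le C_*\sqrt R$ for all small $R$ and all $t\in[t_*,t_*+\sqrt R]$.*

*Proof.* Let $Y(s)=P(2R,s)-P(0,t)$ and $Y_0=Y(t)\ge\frac12g_t((0,R])$. We may assume $Y_0\ge\sqrt R$. As long as $P(0,s)-P(0,t)\le Y_0/2$, we have $g_s((0,2R])\ge Y(s)/2$. Then (2.2) and $Y\ge Y_0$ give

$$
Y(s)\ge\frac{Y_0}2+\frac cR\int_t^sY^2 .
$$

A bounded function cannot satisfy this for longer than $CR/Y_0\le C\sqrt R$. Therefore $Y_0/2\le P(0,t+C\sqrt R)-P(0,t_*)=O(\sqrt R)$. ∎

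### 2.2. The Mass Near the Origin

The next bound is weaker, but it holds at all times. Its proof is an oscillation argument, in the spirit of Hölder estimates for coercive Hamilton–Jacobi equations [3].

**Theorem 2.3.** *There is $\sigma\in(0,1/4]$ such that $g_t((0,R])\le CR^\sigma$ for all $t\in I$ and $R>0$.*

*Proof.* Fix $t\in I$. With $c_1\le1/4$, $\varepsilon\le1/2$ and $\theta\in[3/4,1)$ to be chosen, let

$$
R_k=(c_1\varepsilon)^k,\qquad \omega_k=\omega_0\theta^k,\qquad \tau_k=R_k/\omega_k .
$$

We take $\omega_0\ge M+C_0+1$ so large that $\min I-\tau_0>t_c$. We claim that

$$
P(R_k,t)-P(0,t-\tau_k)\le\omega_k\quad\text{for all }k\ge0.\tag{2.4}
$$

This gives $g_t((0,R_k/2])\le2\omega_k$, and hence the theorem.

The claim holds for $k=0$. Assume it up to $k$, and write $R,\omega,\tau$ for $R_k,\omega_k,\tau_k$. Put $r=R_{k+1}$ and $P_0=P(0,t-\tau)$. On $[t-\tau,t]$ we have $g((0,R_j/2])\le2\omega_j$ for all $j\le k$. The numbers $\omega_j/\sqrt{R_j}$ grow by a factor of at least $3/2$ at each step. Summing over $j$, we get $f((R/2,\infty))\le C\omega/\sqrt R$ on this interval, with an absolute constant.

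By (2.2) there is $s\in[t-2\varepsilon\tau,t-\varepsilon\tau]$ with $g_s((0,r])^2\le Cc_1\omega^2$. Fix $c_1$ so that this implies $g_s((0,r])\le\omega/4$. If $P(0,s)\ge P_0+\omega/4$, then (2.4) holds for $k+1$, because $\tau_{k+1}\le\varepsilon\tau$.

Otherwise, the function $V=P_0+\omega-P(r,\cdot)$ satisfies $V(s)\ge\omega/2$. On $[s,t]$,

$$
V\ge P(R,\cdot)-P(r,\cdot)\ge\tfrac14g([r/2,R/2]).
$$

Hence (2.3) gives

$$
V'\ge-C\frac\omega{\sqrt r}\Big(\frac V{\sqrt r}+\frac\omega{\sqrt R}\Big)-2C_0 .
$$

Since $t-s\le2\varepsilon\tau$ and $\tau\le\omega$, it follows that $V(t)\ge(c-C\sqrt\varepsilon)\,\omega$, with $c$ and $C$ independent of $\varepsilon$ and $\theta$. We choose $\varepsilon$ small and then $\theta$ close to $1$, so that $V(t)\ge(1-\theta)\omega$. This again gives (2.4) for $k+1$. ∎

We can now write the equation as a jump process with a finite source.

**Lemma 2.4.** *Suppose that $g_t$ has no atoms for almost every $t\in I$. Then*

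$$
\frac d{dt}\int\varphi\,dG=\int d\nu\int_{x>y}\Delta_d\varphi(x)\,f(dx)+\int\varphi\,d\Sigma_t,\qquad \nu=2\,\mathbf 1(z<y)\,f(dy)\,G(dz),\tag{2.5}
$$

*where $\int_I|\Sigma_t|([0,\infty))\,dt<\infty$ and $\Sigma_t(\{0\})=-n\int x\,f(dx)$.*

*Proof.* Let $\Sigma$ consist of $B$ and the contribution of the second term in (1.4). The latter does not charge the origin. Its total variation is at most

$$
8\int g(dz)\iint_{z<y<x<y+z}f(dy)f(dx)\le C\sum_{R\in2^{\mathbb Z}}\min\{R^\sigma,R^{-1}\}\,\mathcal N_R .
$$

This is integrable over $I$ by (2.2). ∎

The hypothesis is verified in Theorem 3.2, whose proof does not use Lemma 2.4. There we need only a local version, which holds in general. For a measure $\pi\le\nu$, write $\mathcal A_\pi=\int\Delta_d\,d\pi$. Then for every $\rho>0$,

$$
\partial_tg=\mathcal A_\pi f+S\quad\text{on }(\rho,\infty),\qquad \pi=\mathbf 1(y<\rho/4)\,\nu,\tag{2.6}
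$$

where $S$ has total variation at most $C(1+1/\rho)$. Indeed, order the triples as in (1.4). If $y<\rho/4$, only the first term can see $(\rho,\infty)$. If $y\ge\rho/4$, the weight $(xy)^{-1/2}$ is bounded.

## 3. The Rayleigh–Jeans Singularity and the Equation for the Condensate

We first state the main theorem and the results from which it follows. These are then proved in two subsections. Define the lower semicontinuous function

$$
a(t)=\lim_{r\to0}\ \sup\{\lambda\ge0:\ f_s\ge\lambda/x\text{ on }(0,r)\text{ for all }|s-t|<r\}.
$$

Since $a(t)\ln2\le\liminf_{R\to0}f_t(Z_1(R))$, Fatou's lemma and (2.2) give $a\in L^2(I)$.

**Theorem 3.1.** *Let $G$ be any solution with $E>0$ and $t_c<\infty$. Then:*

*i) The measure $f_t$ is a function for almost every $t>t_c$. The function $a$ belongs to $L^2_{\rm loc}(t_c,\infty)$ and is locally bounded away from zero.*

*ii) For almost every $t>t_c$, and also in $L^2_{\rm loc}(t_c,\infty)$,*

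$$
\lim_{R\to0}\int_R^{2R}\Big|f_t(x)-\frac{a(t)}x\Big|\,dx=0.\tag{3.1}
$$

*iii) The function $n$ is absolutely continuous on every interval $[t_c,T]$, and almost everywhere on it*

$$
\frac{dn}{dt}=n(t)\Big(\frac{\pi^2}6a(t)^2-\int_0^\infty xf_t(x)\,dx\Big).
$$

We do not claim that (3.1) holds at every time or in the supremum norm. The theorem also says nothing about the approach to $t_c$ from the left.

The proof rests on the following four results.

**Theorem 3.2.** *There are $a_0,r_0>0$ such that $f_t\ge a_0/x$ on $(0,r_0)$ for all $t\in I$. For almost every $t\in I$, $f_t$ is absolutely continuous.*

**Theorem 3.3.** *The limit (3.1) holds for almost every $t\in I$.*

The third result controls the differences of $f$ uniformly on all small scales. For $0<\kappa<1$ let

$$
\mathcal E_{R,\kappa}(t)=\sum_{k\ge1}\ \sup_{0\le z\le\kappa R}\Big(\int_{Z_k(R)}|f_t(x+z)-f_t(x)|\,dx\Big)^2 .
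$$

**Theorem 3.4.** *We have $\displaystyle\lim_{\kappa\to0}\limsup_{R\to0}\int_I\mathcal E_{R,\kappa}\,dt=0$.*

**Proposition 3.5.** *Every weak limit point of the measures $\mathcal N_R\,dt$ on $I$, as $R\to0$, is absolutely continuous.*

*Proof of Theorem 3.1.* Part i) follows from Theorem 3.2. Define

$$
\Phi_R=2\iint_{y<x}\Delta_y\varphi_R(x)\,f(x)f(y)\,dx\,dy ,
$$

and take $\varphi=\varphi_R$ in (2.5). The pairs with $z=0$ contribute $n\Phi_R$. For $z>0$ we have $0\le\Delta_d\varphi_R(x)\le\mathbf 1(z<R)\,\Delta_y\varphi_R(x)$, so these pairs contribute at most $CR^\sigma\Phi_R$. A dyadic decomposition of the region $y<R$ gives

$$
\Phi_R\le C\sum_{j\ge0}2^{-j}\mathcal N_{2^{-j}R}.\tag{3.2}
$$

In particular $\Phi_R$ is bounded in $L^1(I)$. Letting $R\to0$ we obtain, in the sense of distributions,

$$
\frac{dn}{dt}+n\int xf\,dx=\lim_{R\to0}n\Phi_R .\tag{3.3}
$$

By (3.2), Proposition 3.5 and a diagonal argument, the limit is an absolutely continuous measure. Since $P(0,\cdot)$ is monotone, $n$ is absolutely continuous on $I$. Moreover, $P(0,\cdot)$ is an infimum of continuous non-decreasing functions, so it is right-continuous. Absolute continuity therefore extends to $[t_c,T]$.

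Next let $Y_R=P(R,\cdot)-P(0,\cdot)$ and $I_\lambda=\{t\in I:Y_R>\lambda\sqrt R\}$. By (2.2), $|I_\lambda|\le C\lambda^{-2}$. We have $Y_R'\ge J_R-n'-C_0$. Integrating the derivative of $(Y_R-\lambda\sqrt R)_+$ over $I$ gives

$$
\int_{I_\lambda}J_R\,dt\le\int_{I_\lambda}(n'+C_0)\,dt+CR^\sigma .
$$

By (2.1) and the definition of $Y_R$, we have $f([3R/4,7R/8))^2\le C\min\{J_R,Y_R^2/R\}$. These functions of $t$ are therefore uniformly integrable along every sequence $R\to0$. By a finite covering, so are the functions $f([R,2R])^2$. Theorem 3.3 and Vitali's theorem now give ii).

It remains to identify the limit in (3.3). Fix $\kappa$, put $r=\kappa^2R$, and split $\Phi_r=\Phi'+\Phi''$ according to whether $y<R$ or $y\ge R$.

The kernel of $\Phi'$ is at most $2(y/r)\mathbf 1(r/2\le x\le2R)$. By ii) and a dyadic summation, $R^{-1}\int_0^{2R}|xf-a|\,dx\to0$ in $L^2(I)$. Hence $\Phi'\to c_\kappa a^2$ in $L^1(I)$, where $c_\kappa$ is the value of $\Phi'$ for $f=1/x$. As $\kappa\to0$,

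$$
c_\kappa\to2\int_0^1\frac{ds}s\int_0^\infty\frac{dx}x\,(sx-|x-1|)_+=-2\int_0^1\frac{\ln(1-s^2)}s\,ds=\frac{\pi^2}6 .
$$

For the other part, $\Phi''\le2\int_R^\infty f(y)\,f([y,y+r])\,dy$. We compare $f([y,y+r])$ with its average over translations by $z\in[0,\kappa R]$, and obtain

$$
\Phi''\le C\big(\kappa\,\mathcal N_R+\sqrt{\mathcal N_R\,\mathcal E_{R,\kappa}}\big).
$$

By (2.2) and Theorem 3.4, $\int_I\Phi''\,dt\to0$ when first $R\to0$ and then $\kappa\to0$. This proves iii). ∎

### 3.1. Convex Lower Barriers

We state three lemmas, deduce Theorems 3.2 and 3.3 from them, and then prove the lemmas.

**Lemma 3.6.** *There is a constant $C_1$ with the following property. Let $[t_1,t_2]\subset I$. Let $F\ge0$ be Lipschitz on $[t_1,t_2]\times[0,\infty)$, convex in $x$, and zero for $x\ge1$. Put $m=\min\{f^{\rm ac},F\}$, $w=f-m$, $\Lambda(t)=\sup_x xF$, and*

$$
S_F=2n\Big[f((x,\infty))+\int_0^\infty w^{\rm ac}(y)\,w^{\rm ac}(x+y)\,dy+\frac mF\int_{y>x}F(x+y)\,w(dy)\Big].
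$$

*Suppose that $f_{t_1}\ge F(t_1,\cdot)$ and that, almost everywhere on $\{m<F\}$,*

$$
\sqrt x\,\partial_tF\le nQ(F,F)-C_1(\Lambda x^\sigma+\sqrt x)F+S_F .\tag{3.4}
$$

*Then $f_t\ge F(t,\cdot)$ for all $t\in[t_1,t_2]$.*

**Lemma 3.7.** *Let $R$ be sufficiently small. Let $q(t)\ge0$ be bounded and measurable on $[t_1,t_2]\subset I$, and suppose that for $0<x<R$*

$$
2n\Big[f((x,\infty))+\int_R^\infty f^{\rm ac}(y)\,f^{\rm ac}(x+y)\,dy\Big]\ge\frac{q(t)}R .
$$

*Then $f_t\ge\alpha(t)/(2R)$ on $(0,R/2)$, where*

$$
\sqrt R\,\alpha'=q-(4M+1)\alpha^2-C_1\sqrt R\,\alpha,\qquad\alpha(t_1)=0.\tag{3.5}
$$

**Lemma 3.8.** *There are $R_*,c_*>0$ and $T>1$ with the following property. Let $t_1\in I$, $R\le R_*$ and $\sqrt R/\lambda\le R_*$, and suppose that $f_{t_1}\ge\lambda/R$ on $(0,R)$. Then $f_t\ge c_*\lambda/x$ on $(0,R/2)$ whenever $|\lambda(t-t_1)/\sqrt R-T|\le1$.*

The barriers are built from the following functions. For $0<\eta\le1$ and $X=x+\eta$, let

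$$
u_0=X^{-1},\qquad u_\sigma=X^{\sigma-1},\qquad H=\big(u_0+u_\sigma-u_0(1)-u_\sigma(1)\big)_+ .
$$

They are convex, and $xH\le2$, $x^\sigma H\le2u_\sigma$. In Appendix B we show that, for $A,\alpha\ge0$ and $L\ge1$, the function

$$
\tilde F=A\,(u_0-u_0(L))_++\alpha H\tag{3.6}
$$

satisfies

$$
Q(\tilde F,\tilde F)\ge(A+\alpha)\big[2c_\sigma\alpha-C\alpha X^\sigma-CA/\sqrt L\big]u_\sigma\qquad(0<x<1).\tag{3.7}
$$

Here $c_\sigma>0$ and $C$ depend only on $\sigma$.

We use these barriers in the rescaled form $F=\frac\lambda R\tilde F(s,x/R)$, with $s=\lambda(t-t_1)/\sqrt R$, and rescale $f$ in the same way. In the new variables (3.4) keeps its form, apart from the first term of $S_F$, which we drop, and the loss term, which becomes

$$
C_1\big(\tilde\Lambda R^\sigma x^\sigma+\lambda^{-1}\sqrt{R}\sqrt x\big)\tilde F,\qquad\tilde\Lambda=\sup_x x\tilde F.\tag{3.8}
$$

*Proof of Theorem 3.2.* Let $t_0=\min I$ and $\delta>0$. The function $t\mapsto\int\min\{x,1\}\,dG_t$ is continuous and positive. Together with conservation of mass and energy, this gives $f_t((r,\infty))\ge c$ on $I$ for some $r>0$. Hence Lemma 3.7 applies with $q=cR$ for all small $R$. The equation for $\alpha/\sqrt R$ does not involve $R$. We conclude that $f_t\ge c_\delta x^{-1/2}$ near zero for $t\ge t_0+\delta$.

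Lemma 3.7 now applies from the time $t_0+\delta$ with $q=c_\delta'R\ln(1/R)$. Then $\alpha/\sqrt R\to\infty$ as $R\to0$, uniformly for $t\ge t_0+2\delta$. So the hypothesis of Lemma 3.8 holds at all these times, with fixed $R$ and $\lambda$ such that $T\sqrt R/\lambda\le\delta$. This proves the lower bound for $t\ge t_0+3\delta$. Since $I$ and $\delta$ are arbitrary, the first assertion follows.

Now let $4\delta<\rho\le r_0$. By the lower bound,

$$
\pi'=2n_0a_0\,\mathbf 1(\delta<y<\rho/4)\,\frac{dy}y\,\delta_0(dz)\le\nu_t .
$$

The measure $\mathcal A_{\pi'}f$ is a locally integrable function minus $4n_0a_0\ln(\rho/4\delta)\,f$. We move this term into the source in (2.6), and apply Lemma A.1 to $e=g-k\sqrt x$. As $k\to\infty$, the contribution of the integrable function tends to zero. For the singular part $f^{\rm s}$ we obtain

$$
\ln(\rho/4\delta)\int_Idt\int\varphi\,df^{\rm s}\le C_{\varphi,\rho},
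$$

with a constant independent of $\delta$. Letting $\delta\to0$ shows that $f_t^{\rm s}=0$ for almost every $t$. ∎

*Proof of Theorem 3.3.* Let $t_*$ be an interior point of $I$ at which $n$ is differentiable and $f_{t_*}$ is a function. Assume also that $t_*$ is a Lebesgue point of $a$ and of $|\Sigma_t|((0,1/j])$ for every $j\in\mathbb N$. Almost every point has these properties. Put $a_*=a(t_*)\in(0,\infty)$.

Fix a nonzero smooth $\phi$ supported in $(1,2)$, with $0\le\phi\le1$. By the definition of $a$, the negative part of $f_{t_*}-a_*/x$ is $o(1/x)$. It is therefore enough to prove that

$$
\limsup_{R\to0}W_R(t_*)\le0,\qquad W_R(t)=\int\phi(x/R)\,\big(f_t-a_*/x\big)(dx).
$$

Suppose instead that $W_R(t_*)\ge2\delta>0$ along a sequence $R\to0$. In the rest of the proof, constants may depend on $t_*$.

Take $\varphi=x^{-1/2}\phi(x/R)$ in (2.5). Then $\Delta_d\varphi\ge-CdR^{-3/2}\mathbf 1(R<x<2R)$. By Lemma 2.2,

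$$
W_R'\ge-CR^{-1/2}-R^{-1/2}|\Sigma_t|((0,2R])\quad\text{on }[t_*,t_*+\sqrt R].
$$

The integral of the last term over this interval tends to zero, by the choice of $t_*$. Hence there is $s_1>0$, independent of $R$, such that $W_R\ge\delta$ on $[t_*,t_*+s_1\sqrt R]$ for small $R$ in the sequence.

For small $\varepsilon>0$, choose $r\le1$ so that $f_t\ge(a_*-\varepsilon)/x$ for $x<r$ and $|t-t_*|<r$. We rescale with $\lambda=1$ and $t_1=t_*$, and use the barrier (3.6) with

$$
A=a_*-3\varepsilon,\qquad L=r/R,\qquad\varepsilon=\alpha(0)\le\alpha(s)\le\alpha_*\le\tfrac14\min\{a_*,\delta\}.
$$

The barrier lies below the solution at $s=0$, and for $x\ge1$ at all times. For $x<1$ we have $m/\tilde F\ge1/2$. Also $w([1,2])\ge\delta/2$ for $s\le s_1$. Thus the last term of $S_F$ is at least $c\delta$.

By (3.7) and (3.8), for $x<1$ the right side of (3.4) is at least

$$
c\alpha u_\sigma-C\alpha+c\delta-o(1)\,u_\sigma\qquad(R\to0).
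$$

Fix $\alpha_*$ small, independently of $\varepsilon$. For $R$ small, depending on $\varepsilon$, this expression is at least

$$
c(\alpha u_\sigma+\delta)\ge c\,\alpha^\gamma\delta^{1-\gamma}X^{-1/2},\qquad\gamma=\frac1{2-2\sigma}<1 .
$$

The left side of (3.4) is at most $C\alpha'X^{-1/2}$ when $\alpha'\ge0$. We may therefore let $\alpha'=c\,\delta^{1-\gamma}\alpha^\gamma$ until $\alpha$ reaches $\alpha_*$, and keep $\alpha$ constant afterwards. Since $\gamma<1$, we get $\alpha\ge\alpha_1>0$ on $[s_1/2,s_1]$, with $\alpha_1$ independent of $\varepsilon$, $\eta$ and $R$.

Choose $\varepsilon\le\alpha_1/6$, apply Lemma 3.6, and let $\eta\to0$. The result is

$$
a(t)\ge a_*+\alpha_1/2\qquad\text{for }\ \tfrac12s_1\sqrt R<t-t_*<s_1\sqrt R .
$$

This is impossible at a Lebesgue point of $a$. ∎

*Proof of Lemma 3.7.* Take $F=\alpha(t)\varphi_R/R$, so that $\Lambda\le\alpha$ and $w=f$ on $[R,\infty)$. For $x<R$, (3.5) gives

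$$
\sqrt x\,\partial_tF\le q/R-(4M+1)\sqrt{x/R}\;\alpha F-C_1\sqrt x\,F .
$$

The negative part of $nQ(F,F)$ is $4nF\int_0^xF\le4M\sqrt{x/R}\,\alpha F$. It remains to absorb $C_1\alpha x^\sigma F$. For $x\ge R/2$ and small $R$, this is at most $\sqrt{x/R}\,\alpha F$. For $x\le R/2$ it is at most $C_1R^\sigma\alpha^2/R$, while the positive part of $nQ(F,F)$ is at least $n_0\alpha^2/(12R)$. Thus (3.4) holds. ∎

*Proof of Lemma 3.8.* By (3.7) there is $X_*\le1/2$ such that $Q(H,H)\ge c_\sigma u_\sigma$ for $X\le X_*$. We use $\tilde F=\alpha(s)H$ with a time-dependent $\eta$:

$$
\alpha'=-C_2\alpha^2,\quad\alpha(0)=X_*/4,\qquad\eta'=-c_2\,\alpha\,\eta^{1/2+\sigma},\quad\eta(0)=X_*/2 .
$$

Then $\tilde F\le1$ at $s=0$. Since $\int^\infty\alpha\,ds=\infty$ and $\sigma<1/2$, the function $\eta$ reaches zero at a finite time, which we call $T-1$. We stop $\eta$ when it reaches an arbitrary small $\eta_1>0$, and consider $0\le s\le T+1$.

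For $X\le X_*$ we have $\sqrt x\,|\partial_\eta H|\le CX^{-3/2}\le C\eta^{-1/2-\sigma}u_\sigma$. Hence, for small $c_2$,

$$
nQ(\tilde F,\tilde F)-\sqrt x\,\partial_s\tilde F\ge\tfrac12n_0c_\sigma\alpha^2u_\sigma .
$$

For $X\ge X_*$ and $x<1$ we have $x\ge X_*/2$ and $|\partial_\eta H|\le C(1-x)\le C'H$. Also $Q(H,H)\ge-8H$ by (B.1). Hence, for large $C_2$, the same difference is at least $\alpha^2H$.

The function $\alpha$ is bounded below on $[0,T+1]$. For small $R_*$, both margins therefore exceed (3.8). We apply Lemma 3.6 and let $\eta_1\to0$. In the limit, $H\ge1/(2x)$ on $(0,1/2)$ for $|s-T|\le1$. ∎

*Proof of Lemma 3.6.* Let $v=F-m$ and $\Omega=G-\sqrt x\,m$. The measure $w$ is carried by the set where $f\ge F$. Fix small $\rho$ and $\delta<\rho/4$, and put $\pi=\mathbf 1(y<\delta)\,\nu[\Omega]$. The measure $\nu[G]-\nu[\Omega]$ has mass at most $2M\int F$. So, by (2.6),

$$
S^\delta=\partial_tg-\mathcal A_\pi f
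$$

is a measure on $(\rho,\infty)$ whose total variation is bounded in time.

*Step 1: a lower bound for $S^\delta$.* We test with $\varphi\ge0$ supported in $(\rho,4)$, and expand (1.5) in powers of $m$. Terms bounded below by $-C\int\varphi\,dw$ will be harmless, and here $C$ may depend on $\delta$, $\rho$ and $F$.

a) The cubic terms without $m$, when two energies lie below $\delta$, give $\mathcal A_\pi w$. The others have bounded weights, so their negative parts are harmless. Among their positive parts we keep $2n\int_\delta^\infty w^{\rm ac}(y)w^{\rm ac}(x+y)\,dy$.

b) For the terms linear in $m$ we use (1.3), with $m$ at the point $x$. The pairs with $y<\delta$ give $\mathcal A_\pi m$. For the other pairs, the terms containing $\varphi(y)$ and $\varphi(z)$ are harmless. Since $b_*=b$ on $(0,y)$, the rest is at least $\int_{y\ge\delta}\mathcal Lm\,d\nu[\Omega]$, where

$$
\mathcal Lm(x)=b(x)[m(x+d)-m(x)]+b(x-d)[m(x-d)-m(x)]+b(x)\mathbf 1(x<y)\,m(x).
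$$

c) The terms with two factors $m$ and one condensate particle give $nQ(m,m)$.

d) The remaining cubic terms contain at least two factors $m$ and no condensate particle. We drop the positive terms in which $\varphi$ is evaluated at the fourth energy. By (1.3), the coefficient of $\varphi(x)$ in $3\sqrt{xyz}\,K_\varphi$ is at least $-\ell$, where

$$
\ell(x;y,z)=2\sqrt{\min\{x,y,z\}}\ \mathbf 1(|y-z|\le x).
$$

The symmetric statements hold for $\varphi(y)$ and $\varphi(z)$. Using $m\le\Lambda/y$ and Theorem 2.3,

$$
\iint\ell\,m(y)\,dy\,f(dz)\le C\Lambda\int\Big[\mathbf 1(z\le2x)\Big(2+\ln\frac{3x}z\Big)+\mathbf 1(z>2x)\Big(\frac xz\Big)^{3/2}\Big]g(dz)\le C\Lambda x^\sigma .
$$

Up to harmless terms, this part is thus at least $-C\Lambda x^\sigma m$, with $C$ depending only on $G$ and $I$.

e) Finally, $B\ge2nf((x,\infty))-C\sqrt x\,(m+w)$ on $(0,4)$.

Altogether, $S^\delta\ge s^\delta-Cw$ with

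$$
s^\delta=\int_{y\ge\delta}\mathcal Lm\,d\nu[\Omega]+nQ(m,m)-C_1(\Lambda x^\sigma+\sqrt x)F+2n\Big[f((x,\infty))+\int_\delta^\infty w^{\rm ac}(y)w^{\rm ac}(x+y)\,dy\Big].
$$

*Step 2: an inequality for $v^2$.* Let $\chi\ge0$ be Lipschitz and supported in $[2\rho,3]$, increasing on $[2\rho,3\rho]$ and equal to $1$ on $[3\rho,2]$. For $k>0$, apply Lemma A.1 to $e=\sqrt x\,(F-k)-g$. Here $e^+=\sqrt x\,(v-k)_+$, and $w$ is carried by $\{e<0\}$. Integrating the resulting inequalities over $k$, we find

$$
\frac12\int\chi\sqrt x\,v(t)^2dx\le\int_{t_1}^t\!\!\int\Big[\tfrac12v^2\mathcal A_\pi\chi+\chi v\,\big(\sqrt x\,\partial_tF-\mathcal A_\pi F-s^\delta\big)\Big]dx\,dt'.\tag{3.9}
$$

Since $\int d\;d\pi\le M^2\sqrt\delta$, the two terms containing $\mathcal A_\pi$ vanish as $\delta\to0$.

*Step 3: positivity.* For $x>y$ we have $\mathcal LF=\Delta_dF\ge0$ by convexity. For $x<y$ we have $\mathcal LF\ge b(x)F(x+d)$, because $F$ is non-increasing.

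Write $m=\theta F$ with $0\le\theta\le1$, and let a bar denote evaluation at $x+d$. The ground state representation (cf. [10]) gives

$$
\int\chi v\,\mathcal Lm=\int\chi v\,\theta\,\mathcal LF+\int bF\bar F\,(\bar\theta-\theta)\big[\chi(\bar\theta-\theta)+(\chi-\bar\chi)(1-\bar\theta)\big].
$$

The last integral is at least $-\|F\|_\infty^2\min\{d,3\rho\}$. After integration against $\nu[\Omega]$, this error is $O(\sqrt\rho)$. In the first integral we keep only the pairs with $z=0$, which produce the last term of $S_F$.

We now let $\delta\to0$ and then $\rho\to0$ in (3.9), using monotone convergence for the source terms. By (3.4),

$$
\frac12\int\sqrt x\,v(t)^2dx\le\int_{t_1}^t n\int v\,[Q(F,F)-Q(m,m)]\,dx\,dt' .
$$

Since $0\le m\le F$, the bracket is at most $4\|F\|_\infty\int v$. Since $v$ is supported in $[0,1]$, we have $(\int v)^2\le2\int\sqrt x\,v^2$. Grönwall's inequality gives $v=0$. ∎

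### 3.2. Evolution of the Differences

#### 3.2.1. Derivation of the Inequality for Differences

Let $\zeta\le1$ be a smooth even probability density supported in $[-1,1]$. A superscript $h$ denotes convolution with $\zeta_h=h^{-1}\zeta(\cdot/h)$. We study the averaged difference

$$
e=g-g^h,\qquad D=x^{-1/2}e^+\le f .
$$

Write $\iota=\mathbf 1(x>y)$. With the functions $k_{x'}$ of Appendix A, put

$$
j_y=\iota g-(\iota g)^h,\qquad c_y=\int_{x'>y}k_{x'}\,g(dx').
$$

By Theorem 3.2, Lemma 2.4 applies. It gives, on $(7h,\infty)$,

$$
\partial_te=\int\Delta_d\big(x^{-1/2}j_y-c_y\big)\,d\nu+\Sigma-\Sigma^h .
$$

For $y<7h/4$ we have $j_y=e$ at all points that enter this equation. These pairs form the measure $\pi$ of Lemma A.1, and everything else forms the source.

For the other pairs write $(\iota g)^h=\tilde\iota g^h$. Here $0\le\tilde\iota\le1$, and $\tilde\iota=\iota$ for $|x-y|>h$. Then

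$$
j_y=\iota e+(\iota-\tilde\iota)g^h=\tilde\iota e+(\iota-\tilde\iota)g .
$$

Set $\beta_y=\mathbf 1(|x-y|\le h)\min\{g,g^h\}$. The two formulas show that $j_y\le\iota e^++\beta_y$ everywhere, and that $j_y\ge\iota e^+-\beta_y$ on $\{e\ge0\}$. For Lipschitz $\varphi\ge0$ with compact support in $[8h,\infty)$, Lemma A.1 therefore yields

$$
-\int\varphi\,dg_{\min I}\le\int_I(I_0+I_1+I_2+I_3)\,dt,\tag{3.10}
$$

where

$$
I_0=\int d\nu\int_{x>y}D\,\Delta_d\varphi\,dx,\qquad I_1=\int d\nu\int x^{-1/2}\beta_y\,(\Delta_d+4)\varphi\,dx,
$$

$$
I_2=\int d\nu\int\varphi\,|\Delta_dc_y|\,dx,\qquad I_3=\int\varphi\,d|\Sigma-\Sigma^h| .
$$

Thus the positive part of the difference follows the same jump process as $g$, up to three errors. We do not show that $I_1$ is small for a given $h$. The minimum in $\beta_y$ makes it small on average over $h$.

#### 3.2.2. The Proofs of Theorem 3.4 and Proposition 3.5

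*Proof of Theorem 3.4.* Fix $\varepsilon=1/N\le1/16$ and $X_0>0$. Let $R<X_0$ and $h\in\{\varepsilon R,\varepsilon^2R,\dots,\varepsilon^NR\}$. In (3.10) we take

$$
\varphi=\Big(1-\frac{8h}R\Big)\min\{1,(2-x/X_0)_+\}-\varphi_R+\frac{8h}R\varphi_{8h}.
$$

This function is supported in $[8h,2X_0]$, and $0\le\varphi\le\min\{x/R,1\}$. We estimate the four terms in turn.

i) Using $D\le f$, (2.1) and the convexity of $\varphi_R$ and $\varphi_{8h}$, we get

$$
I_0\le-\frac{n_0}8\mathcal N_R[D]+8\varepsilon J_{8h}+\frac C{X_0}\|g-g^h\|_{L^1}.
$$

By Theorem 3.2 and dominated convergence, the last term tends to zero in $L^1(I)$ as $R\to0$.

ii) Only $y>3h$ contributes to $I_1$, and there $(\Delta_d+4)\varphi\le C\min\{y/R,1\}$ on the support of $\beta_y$. We bound $\beta_y$ by $g^h$ when $|x-y|\le\varepsilon h$, and by $g$ otherwise:

$$
\int\beta_y\,dx\le g(\{\varepsilon h<|x-y|\le h\})+2\varepsilon\,g([y-2h,y+2h]).
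$$

The sets in the first term are disjoint for the $N$ values of $h$. The average of $I_1$ over these values is therefore at most

$$
C\varepsilon\int\frac{g([y-R/4,y+R/4])}{y\vee R}\,g(dy)\le C\varepsilon\Big(\frac{g((0,3R])^2}R+\mathcal N_R\Big).
$$

By (2.2), its time integral is at most $C\varepsilon$.

iii) Only $x'>3h$ contributes to $I_2$, and $\varphi\le3\min\{x'/R,1\}$ on the support of $\Delta_dk_{x'}$. By (A.1) and $\min\{d,h\}\le\sqrt{yh}$,

$$
I_2\le C\sqrt h\int\frac{g((0,x'])}{x'\vee R}\,f(dx')\le C\sqrt h\sum_{r\in2^{\mathbb Z}}\frac{g((0,r])^2}{\sqrt r\,(r\vee R)} .
$$

By (2.2), its time integral is at most $C\sqrt{h/R}\le C\sqrt\varepsilon$.

iv) We have $I_3\le2|\Sigma_t|((0,3X_0])$. The left side of (3.10) is at least $-CX_0^\sigma$.

We average (3.10) over $h$, let $R\to0$, and then let $X_0\to0$. This gives

$$
\limsup_{R\to0}\ \frac1N\sum_h\int_I\mathcal N_R[D]\,dt\le C\sqrt\varepsilon .\tag{3.11}
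$$

It remains to pass from $D$ to the differences in $\mathcal E$. Let $Z=Z_k(2R)$ with $k\ge1$, and let $Z'$ be its $R$-neighbourhood. Choose a cutoff $\chi$ with Lipschitz constant $4/R$, equal to $1$ within distance $R/4$ of $Z$ and to $0$ beyond distance $R/2$. Then

$$
\int\chi\,|g-g^h|=2\int\chi\,e^++\int\chi\,(g^h-g)\le2e^+(Z')+4\varepsilon\,g(Z').
$$

For $0\le z\le\varepsilon^{N+1}R\le\varepsilon h$, we also have $\int_Z|g^h(\cdot+z)-g^h|\le C\varepsilon\,g(Z')$. It follows that

$$
\int_Z|f(\cdot+z)-f|\le C\big(D(Z')+\varepsilon f(Z')\big).
$$

Hence $\mathcal E_{2R,\kappa}\le C\mathcal N_R[D]+C\varepsilon^2\mathcal N_R$ for each of our values of $h$, whenever $\kappa\le\varepsilon^{N+1}/2$. The theorem follows from (3.11) and (2.2). ∎

*Proof of Proposition 3.5.* Fix $\kappa$ and put $r=\kappa R$. For $Z=Z_k(R)$ and $0<z<r$, we have $f\le\sqrt{f\,f(\cdot+z)}+|f(\cdot+z)-f|$. Therefore

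$$
f(Z)\le\Big(R\int_Zf(y)f(y+z)\,dy\Big)^{1/2}+\int_Z|f(y+z)-f(y)|\,dy .
$$

Squaring and summing over $k$ gives $\mathcal N_R\le2R\int_R^\infty f(y)f(y+z)\,dy+2\mathcal E_{R,\kappa}$. So Lemma 3.7 applies on $I$, at the scale $r$, with

$$
q=\kappa n_0\,(\mathcal N_R-2\mathcal E_{R,\kappa})_+ .
$$

Let $\alpha$ be the corresponding solution of (3.5). Since $f\ge\alpha/(2r)$ on $(0,r/2)$, Theorem 2.3 gives $\sqrt r\,\alpha\le Cr^\sigma$. By (3.5), the measures $q\,dt$ and $(4M+1)\alpha^2dt$ have the same weak limits as $R\to0$.

Now let $\lambda\ge1$. If $\alpha(t)\ge4\lambda$, then Lemma 3.8 at the scale $r/2$ gives $a(t+T\sqrt{r/2}/\lambda)\ge c_*\lambda$. Since translations preserve Lebesgue measure, for all small $R$ we have

$$
|\{t\in I:\alpha\ge4\lambda\}|\le|\{t\in I+[0,1]:a\ge c_*\lambda\}|\qquad\text{for every }\lambda\ge1 .
$$

Because $a\in L^2_{\rm loc}$, the functions $\alpha^2$ are uniformly integrable. Hence every weak limit of $q\,dt$ is absolutely continuous.

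Consequently, the singular part of any weak limit of $\mathcal N_R\,dt$ has mass at most $2\limsup_{R\to0}\int_I\mathcal E_{R,\kappa}\,dt$. By Theorem 3.4, this tends to zero with $\kappa$. ∎

## Appendices

## A. A Kato Inequality for the Small Jumps

Let $k_{x'}(x)=\zeta_h(x-x')\,(x'^{-1/2}-x^{-1/2})$. For $x'\ge2h$ we have $\|k_{x'}\|_{L^1}\le Chx'^{-3/2}$ and $\|\partial_xk_{x'}\|_{L^1}\le Cx'^{-3/2}$. Therefore

$$
\|\Delta_dk_{x'}\|_{L^1}\le C\min\{d,h\}\,x'^{-3/2}.\tag{A.1}
$$

This is a commutator estimate of the type introduced by DiPerna and Lions [5].

**Lemma A.1.** *Let $0\le\pi_t\le\nu_t$ be carried by $\{y<\rho/4\}$. Let $e_t$ be signed measures on $(\rho/2,\infty)$, locally bounded uniformly in $t\in[t_1,t_2]$. Suppose that*

$$
\partial_te=\mathcal A_\pi(x^{-1/2}e)+S\quad\text{weakly on }(\rho,\infty),
$$

*where the local total variation of $S$ is integrable in time. Then, for Lipschitz $\varphi\ge0$ with compact support in $(\rho,\infty)$,*

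$$
\Big[\int\varphi\,de^+\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(\int x^{-1/2}\mathcal A_\pi\varphi\,de^++\int_{\{e>0\}}\varphi\,dS+\int_{\{e=0\}}\varphi\,dS^+\Big)dt .
$$

*The sets are defined by densities with respect to any measure dominating $e_t$ and $S_t$.*

*Proof.* After mollification,

$$
\partial_te^h=\mathcal A_\pi(x^{-1/2}e^h)+\int\mathcal A_\pi k_{x'}\,e(dx')+S^h .
$$

Since $\int\min\{d,h\}\,d\nu\le M^2\sqrt h$, (A.1) shows that the middle term is $O(\sqrt h)$ in $L^1_{\rm loc}$.

Multiply the equation by $\varphi\,\mathbf 1(e^h>0)$. For every $\tau>0$ we have

$$
\mathbf 1(e^h>0)\,\Delta_d(x^{-1/2}e^h)\le\Delta_d\big(x^{-1/2}(e^h)^+\big),\qquad\mathbf 1(e^h>0)\,S^h\le\frac{(e^h+\tau S^h)^+-(e^h)^+}\tau .
$$

For any signed measure $\mu$, the measures $(\mu^h)^+$ converge weakly to $\mu^+$. We may therefore integrate, move $\Delta_d$ onto $\varphi$, and let $h\to0$. Letting $\tau\to0$ then gives the claim by dominated convergence. ∎

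## B. Computations for the Barriers

We prove (3.7). If $F\ge0$ is convex, then

$$
Q(F,F)(x)=2\int_0^{x/2}F(y)\,\Delta_yF(x)\,dy+2\int_{x/2}^\infty F(y)F(x+y)\,dy-4F(x)\int_{x/2}^xF\ \ge\ -4F(x)\int_{x/2}^xF.\tag{B.1}
$$

In particular $Q(u_\sigma,u_\sigma)\ge-4X^\sigma u_\sigma$.

**Lemma B.1.** *We have $Q(u_0,u_0)\ge0$ and $Q(u_0,u_\sigma)\ge c_\sigma u_\sigma$, where $c_\sigma=2\int_0^1(1-s)(1-s^\sigma)\,ds$.*

*Proof.* Direct integration gives

$$
Q(u_0,u_0)=2\ln\frac X\eta\,\Big[\frac1{X+\eta}+\frac1{X-\eta}-\frac2X\Big]\ge0 .
$$

Let $k(x,y)$ be the bracket in (1.6) for $F_1=u_0$, and let $Y=y+\eta$. Then

$$
Q(u_0,u_\sigma)=X^\sigma Q(u_0,u_0)+\int_\eta^\infty k(x,y)\,(Y^\sigma-X^\sigma)\,\frac{dY}Y .
$$

Put $\epsilon=\eta/X$. At the points $Y=sX$, with $\epsilon<s<1$, and $Y=X/s$, with $0<s<1$, the values of $Xk$ are respectively

$$
k_-=\frac{2(s-\epsilon)^2}{1-(s-\epsilon)^2},\qquad k_+=\frac{2s}{1-s^2(1-\epsilon)^2}\ge2s .
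$$

Since $s-\epsilon\le s(1-\epsilon)$, we have $k_-\le sk_+$. This is the upward bias of the kernel used in [1]. The integral is therefore at least

$$
u_\sigma\int_0^1k_+\big[(s^{-\sigma}-1)-s(1-s^\sigma)\big]\frac{ds}s\ge c_\sigma u_\sigma .\qquad∎
$$

Now write $\tilde F=U-V$, where $U=(A+\alpha)u_0+\alpha u_\sigma$. By Lemma B.1,

$$
Q(U,U)\ge2c_\sigma(A+\alpha)\,\alpha\,u_\sigma-4\alpha^2X^\sigma u_\sigma .\tag{B.2}
$$

The function $V$ is non-increasing and constant on $[0,1]$. It satisfies $0\le V\le U$ and

$$
V(y)\le A\min\{y^{-1},L^{-1}\}+2\alpha\min\{y^{\sigma-1},1\}.
$$

For $x<1$, formula (1.6) with $F_1=V$ gives

$$
2Q(V,U)\le4\int_0^\infty U(x+y)V(y)\,dy-4U(x)\int_0^xV,\qquad Q(V,V)\ge-4U(x)\int_0^xV .
$$

Moreover $U(x+y)\le C(A+\alpha)X^{-\sigma}y^{\sigma-1}$. Therefore

$$
Q(\tilde F,\tilde F)\ge Q(U,U)-C(A+\alpha)\big(AL^{\sigma-1}+\alpha\big)X^{-\sigma}.
$$

Since $\sigma\le1/4$ and $X\le2$, we have $X^{-\sigma}\le CX^\sigma u_\sigma$. Together with (B.2), this proves (3.7).
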